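# Exact asymptotics of the semidefinite relaxation for group synchronization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting value of the standard semidefinite relaxation for group synchronization, and the structure of all its near-optimal solutions, at every fixed signal-to-noise ratio. For $\mathbb Z_2$ and $U(1)$ this proves the formulas for the estimation error that Javanmard, Montanari and Ricci-Tersenghi predicted in 2016 by the cavity method. The theorem holds for $O(d)$ and $U(d)$ for every $d$, and gives the exact error after rounding to any closed subgroup. It also covers non-Gaussian noise, outliers, and random measurement graphs whose average degree diverges arbitrarily slowly.

## 1. Introduction

### 1.1 The problem

Fix $\mathbb F\in\{\mathbb R,\mathbb C\}$ and $d\ge1$. Let $\mathcal U$ be $O(d)$ or $U(d)$ accordingly, and put $N=nd$. The unknowns are $G_1,\dots,G_n\in\mathcal U$, stacked into $G\in\mathbb F^{N\times d}$. In the *Gaussian model* we observe the Hermitian block matrix $Y$ with $Y_{ii}=0$ and
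$$Y_{ij}=\frac\lambda nG_iG_j^*+W_{ij}\qquad(i<j).$$
The entries of the $W_{ij}$ are independent centered Gaussians of variance $1/N$, circularly symmetric if $\mathbb F=\mathbb C$. The semidefinite relaxation of least squares is
$$\mathrm{SDP}(Y)=\max_{X\in\mathcal X}\langle Y,X\rangle,\qquad \mathcal X=\{X\succeq0:\ X_{ii}=I_d\text{ for all }i\}.$$
We keep $\lambda\ge0$ fixed and let $n\to\infty$. The abbreviation "whp" means with probability tending to one.

### 1.2 Previous results

Precise guarantees for least squares and its relaxation have required a strong signal.

- The relaxation is tight when $\lambda\gtrsim\sqrt{\log n}$. See Zhong and Boumal [ZB] and Ling [Li], following [BBS].
- As $\lambda\to\infty$, its error is optimal to leading order for $U(1)$ [GZ1], and has the optimal exponent for $\mathbb Z_2$ [FC]. Iterated polar decomposition is optimal to leading order for $O(d)$ and $SO(d)$ [GZ2].
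- Liu, Yue and So [LYS] treat closed subgroups of $O(d)$ by the generalized power method. They obtain near-optimal error bounds when $\lambda$ exceeds a large constant.

For general fixed $\lambda$, Montanari and Sen [MS] proved in the $\mathbb Z_2$ case that $\mathrm{SDP}(Y)/n\to2$ if $\lambda\le1$. For $\lambda>1$ they showed that the value stays bounded away from $2$ and that the relaxation yields some nontrivial estimate. Mei, Misiakiewicz, Montanari and Oliveira [MMMO] proved nontrivial correlation for the local maxima of low-rank factorizations. These results identify neither the value nor the error for any $\lambda>1$. Exact analyses at fixed $\lambda$, such as [DAM], concern Bayes and message-passing estimators, which use the noise model.

Javanmard, Montanari and Ricci-Tersenghi [JMR] predicted the exact error of the relaxation for $\mathbb Z_2$ and $U(1)$ by a non-rigorous cavity calculation. To our knowledge this prediction has remained open. We prove it and extend it to all $d$.

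### 1.3 New results

For a random $d\times d$ matrix $A$, write $\tau(A)=d^{-1}\,\mathbb E\operatorname{Re}\operatorname{tr}A$. Let $Z$ be a $d\times d$ Gaussian matrix over $\mathbb F$ with independent centered entries of variance $1/d$.

Given $\mu\ge0$, $q\in(0,1)$ and $r\ge0$, put $\varepsilon=1-q$. For $x\ge0$ let $\rho(x)$ be the positive root of
$$\frac{x}{(\rho+r)^2}+\frac{\varepsilon}{\rho^2}=1.$$
Define the random matrices
$$H=\mu I+\sqrt q\,Z,\qquad \rho=\rho(HH^*),\qquad w=\rho^{-1},\qquad u=(\rho+r)^{-1}H.$$
They satisfy $uu^*+\varepsilon w^2=I$. Consider the equations
$$\mu=\lambda\,\tau(u),\qquad q=\tau(uu^*),\qquad r=\tau(w)-\tau(Z^*u)/\sqrt q. \tag{1}$$
For $d=1$ these are the cavity equations of [JMR]. For $\lambda\le1$ we instead set $q=0$, $\varepsilon=1$, $u=0$ and $\rho=w=I$.

Call $X\in\mathcal X$ **$\eta$-typical** if there is $U\in\mathbb F^{N\times d}$, with blocks $U_i$, such that
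$$\|X-UU^*\|_F\le\eta n,\qquad \mathsf W_2\Big(\frac1n\sum_i\delta_{G_i^*U_i},\ \mathrm{Law}(u)\Big)\le\eta .$$
Here $\mathsf W_2$ is the Wasserstein distance for the Frobenius norm.

**Assumption (A).** The $G_i$ are deterministic, $Y$ is Hermitian, $Y_{ii}=0$, and the blocks $(Y_{ij})_{i<j}$ are independent. Uniformly in $i<j$, the first and second moments of the real coordinates of $Y_{ij}$ are within $o(1/n)$ of those in the Gaussian model, and $\mathbb E\|Y_{ij}\|_F^3=o(1/n)$.

**Theorem 1.** *Fix $\mathbb F$, $d$ and $\lambda\ge0$, and assume (A).*

*(a) If $\lambda>1$, then (1) has exactly one solution with $\mu>0$, $0<q<1$ and $r>0$.*

*(b) In probability, $\mathrm{SDP}(Y)/N\to\Phi:=\tau(\rho)+\tau(w)$.*

*(c) For every $\eta>0$ there is $\eta'>0$ such that, whp, every $X\in\mathcal X$ with $\langle Y,X\rangle\ge\mathrm{SDP}(Y)-\eta'N$ is $\eta$-typical.*

**Corollary 2 (the prediction of [JMR]).** *Let $\lambda>1$ and let $X$ be any maximizer. The following limits hold in probability. The top $d$ eigenvalues of $X/n$ tend to $q$, the next one tends to $0$, and $\operatorname{rank}X\to\infty$.*

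*Let $\hat U$ consist of the top $d$ orthonormal eigenvectors multiplied by $\sqrt{nq}$. For a suitable random $O\in\mathcal U$, the empirical law of $G_i^*\hat U_iO$ tends to $\mathrm{Law}(u)$ in $\mathsf W_2$. In particular,*
$$\min_{t\in\mathbb R,\ A\in\mathcal U}\frac1N\|t\hat UA-G\|_F^2\ \longrightarrow\ 1-\frac{\mu^2}{\lambda^2q}.$$
*For $\mathbb Z_2$, the overlap $n^{-1}|\langle\operatorname{sign}\hat U,G\rangle|$ tends to $\mathbb P(|Z|\le\mu/\sqrt q)$.*

**Corollary 3 (all closed subgroups).** *Let $\lambda>1$, and let the $G_i$ lie in a closed subgroup $\mathfrak G\subseteq\mathcal U$ with nearest-point projection $\Pi$. There is a rounding $\hat G\in\mathfrak G^n$ of $\hat U$ such that, for a random $g_0\in\mathfrak G$, the empirical law of $G_i^*\hat G_ig_0^*$ converges weakly in probability to the law of $\Pi(\mu I+\sqrt qZ)$.*

Let $\mathcal V_k=\{V\in\mathbb F^{N\times k}:V_iV_i^*=I_d\text{ for all }i\}$.

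**Corollary 4 (nonconvex methods).** *Let $\mathbb F=\mathbb R$ and $\eta>0$. For every sufficiently large fixed $k$, whp every local maximizer $V$ of $\langle Y,VV^*\rangle$ on $\mathcal V_k$ has $VV^*$ $\eta$-typical.*

Assumption (A) covers the following models. In the first two, each pair is observed independently with probability $p$, where $np\to\infty$, and unobserved blocks are zero.

- **Additive noise**, as in [LYS]. We observe $G_iG_j^*+\sigma\Theta_{ij}$, where $\Theta_{ij}$ has independent standardized real entries with bounded third absolute moments. Divide by $\sigma\sqrt{npd}$. Then $\lambda=\lim\sqrt{np/d}\,/\sigma$.
- **Outliers.** We observe $G_iG_j^*$ with probability $\theta$, and a Haar element of $\mathfrak G$ otherwise. Divide by $\sqrt{np}$. Then $\lambda=\lim\theta\sqrt{np}$. By Schur orthogonality, (A) holds for $O(d)$, $U(d)$, $SO(d)$ with $d\ge3$, $\mathbb Z_m\subset U(1)$ with $m\ge3$, and $S_{d+1}$ in its standard representation.
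- **The two-community block model**, with edge probabilities $a/n$ and $b/n$ and diverging average degree $o(n)$. Take the centered, normalized adjacency matrix. Then $\lambda=\lim(a-b)/\sqrt{2(a+b)}$.

We do not treat the separate predictions of [JMR] for bounded average degree.

### 1.4 Method

We replace the noise matrix by $\ell+\ell^*$, where $\ell$ is an isometry from a Gaussian $L^2$ space into its first chaos. The Sudakov–Fernique inequality bounds the relaxation above by a supremum over *all* such $\ell$. Gaussian conditioning bounds it below using *one* adapted $\ell$. We then solve the limiting problem by a dual certificate and find that the answer does not depend on $\ell$. Positivity of the certificate reduces to one scalar inequality, Proposition 6.

Several ingredients have precedents. The form $\ell+\ell^*$ recalls Voiculescu's model of a semicircular element. The fixed-point iteration and the conditioning follow Bolthausen [Bo] and Bayati–Montanari [BM]. The high-rank part of the solution is built in the spirit of incremental message passing [Mo]. A bounded-rank Gaussian comparison at $\lambda=0$ appears in [BN]. Section 6 adapts the rounding and Lindeberg arguments of [MS]; see also [BKS].

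## 2. The fixed-point equations

### 2.1 Gaussian calculus

Put $\iota=1$ if $\mathbb F=\mathbb R$ and $\iota=0$ if $\mathbb F=\mathbb C$. Write $\|A\|^2=\tau(AA^*)$. We also use $w=1/\rho$ and $h=1/(\rho+r)$ as scalar functions of $x$. With
$$K=r/\sqrt\varepsilon,\qquad a=\sqrt\varepsilon\,w\in(0,1],$$
the equation defining $\rho$ becomes
$$x=\varepsilon(1-a^2)(K+1/a)^2. \tag{2}$$
So $\rho$ is smooth and strictly increasing on $[0,\infty)$, with derivatives of polynomial growth, and $\sqrt\varepsilon\le\rho\le\sqrt{x+\varepsilon}$.

Let $x_j=\sigma_j^2$ be the eigenvalues of $HH^*$, and put $w_j=w(x_j)$, $h_j=h(x_j)$. Square brackets denote divided differences. The law of $Z$ is invariant under conjugation by $\mathcal U$ and under complex conjugation. Hence the expectation of any word in $Z,Z^*,u,u^*,w$ is a real multiple of $I$.

Let $F$ be a smooth map on $\mathbb F^{d\times d}$ with derivative of polynomial growth. Suppose that $F(AHB)=AF(H)B$ for $A,B\in\mathcal U$, and that $F(\operatorname{diag}\sigma)=\operatorname{diag}(\sigma_jf_j)$ with real $f_j=f_j(x_1,\dots,x_d)$. Differentiating the equivariance at $\operatorname{diag}\sigma$ shows that $DF$ multiplies the Hermitian and skew-Hermitian directions supported on the entries $(j,k),(k,j)$ by, respectively,
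$$\frac{\sigma_jf_j-\sigma_kf_k}{\sigma_j-\sigma_k}\quad(j\ne k),\qquad\qquad\frac{\sigma_jf_j+\sigma_kf_k}{\sigma_j+\sigma_k}.$$
These multipliers and the real diagonal directions give the divergence of $F$. Gaussian integration by parts therefore yields
$$\frac{\tau(Z^*F(H))}{\sqrt q}=\frac1{d^2}\mathbb E\Big[\sum_j\big(f_j+(1+\iota)x_j\partial_{x_j}f_j\big)+\sum_{j\ne k}\frac{x_jf_j-x_kf_k}{x_j-x_k}\Big]. \tag{3}$$
For $F(H)=f(HH^*)H$, the right side equals
$$\tau(f(HH^*))+\frac1{d^2}\mathbb E\sum_{j,k}(1+\iota\mathbf 1_{j=k})\frac{x_j+x_k}2f[x_j,x_k]. \tag{4}$$

Now take $F=u$. Since $h$ decreases in $\sigma$ and $\sigma h=\sqrt{1-a^2}$ increases, all multipliers, including the diagonal ones, lie in $[0,(h_j+h_k)/2]$. Thus $\|Du(H)[Z'']\|^2\le\tau(h^2)$ for an independent copy $Z''$ of $Z$.

Regard $u$ as a function of $Z$, and let $Z'=tZ+\sqrt{1-t^2}Z''$ with $t\in[-1,1]$. Hermite expansion and the inequality $1-t^j\le j(1-t)$ give
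$$\|u(Z)-u(Z')\|^2\le q\,\tau(h^2)\,\|Z-Z'\|^2. \tag{5}$$

### 2.2 Existence

**Proposition 5.** *For $\lambda>1$, the system (1) has a solution with $\mu>0$, $0<q<1$ and $r>0$.*

*Proof.* For $\mu\ge0$, $q\in[0,1]$ and $r\ge0$, put
$$\varphi(x)=\inf_{s>0}\Big\{s+\frac x{s+r}+\frac\varepsilon s\Big\},\qquad L=rq+\tau(\varphi(HH^*)),\qquad R(\mu,q)=\inf_{r\ge0}L-\frac{\mu^2}\lambda .$$
For $0<q<1$ the infimum defining $\varphi$ is attained at $\rho(x)$.

The function $R$ is upper semicontinuous. Taking $r=0$ and using Jensen's inequality gives $R\le2\sqrt{1+\mu^2}-\mu^2/\lambda$. So $R$ attains its maximum, and $R(0,q)\le2$. Letting $r\to\infty$ gives $R(\mu,0)\le2$.

*The maximum exceeds 2.* Choose a bounded random matrix $v$ with $\|v\|\le1$, $\tau(v)>0$ and
$$\gamma:=\lambda\tau(v)^2+2\tau(Z^*v)-2>0.$$
A truncation of $\sqrt{1-\lambda^{-2}}\,I+Z/\lambda$ works, because that matrix has $\gamma=\lambda+\lambda^{-1}-2$. For small $q>0$ let $s=(I-qvv^*)^{1/2}$. Completing squares gives, for every $r$,
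$$2\sqrt q\,\tau(H^*v)+2\sqrt\varepsilon\,\tau(s)\le q\tau(v^*(\rho+r)v)+\tau(H^*(\rho+r)^{-1}H)+\tau(s\rho s)+\varepsilon\tau(w)\le L.$$
With $\mu=\lambda\sqrt q\,\tau(v)$ we obtain $R\ge2+\gamma q-O(q^2)>2$. So every maximizer has $\mu>0$ and $q>0$.

*Derivatives.* For $0<q<1$,
$$\partial_\mu L=2\tau(u),\qquad \partial_qL=r+\frac{\tau(Z^*u)}{\sqrt q}-\tau(w),\qquad \partial_rL=q-\tau(uu^*)=\varepsilon(\tau(w^2)-1).$$
The last expression increases strictly in $r$, with limit $q>0$. So the minimizing $r$ is unique and continuous in $(\mu,q)$, and $R$ is differentiable by the envelope theorem. Formula (4) with $f=w$ shows that $\partial_qL<0$ when $r=0$.

*The boundary $q=1$.* At $q=1$ we have $\tau((HH^*)^{-1})=\infty$. Indeed, a diagonal entry of $(HH^*)^{-1}$ is the inverse squared distance from one row to the span of the others. Conditionally on those rows, the distance is the modulus of a nondegenerate Gaussian in $\mathbb F$.

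By Fatou's lemma, for fixed $\mu$ and all $q<1$ close to $1$ we have $\partial_rL>0$ at $r=0$, so the minimizer is $r=0$. There $R=L|_{r=0}-\mu^2/\lambda$ is strictly decreasing in $q$, and its limit as $q\uparrow1$ is at least $R(\mu,1)$. So every maximizer has $q<1$.

At a maximizer, $\partial_qR=0$ forces $r>0$, and hence $\partial_rL=0$. The three stationarity conditions are (1). ∎

For $\lambda>1$ we now fix any such solution. Uniqueness is proved in Section 6. Note that $\tau(w^2)=1$.

## 3. The stability inequality

Put $m=\tau(u)=\mu/\lambda$, $\chi=\tau(w)$, $b=\tau(wu)$ and $c=\tau(u^*wu)$.

**Proposition 6.** *For $\lambda>1$ we have $\lambda(\chi-b^2/c)<1$.*

*Proof.* **Step 1: reformulation.** Define
$$\delta=1-\frac{\tau(Z^*wu)}{\sqrt q},\qquad \nu=-\frac{\tau(wZ)}{\sqrt q},\qquad \omega=\frac{\tau(Z^*wZ)-\chi}q .$$
Multiply the identity $wH=u+rwu$ on the left by $u^*$, $I$ and $Z^*$ in turn. Applying $\tau$ and (1) gives
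$$\mu b=rc+q\delta,\qquad \mu\chi=m+rb+q\nu,\qquad \mu\nu=r\delta+q\omega. \tag{6}$$
Consequently
$$\mu c\Big(\frac1\lambda-\chi+\frac{b^2}c\Big)=q(b\delta-c\nu)=\frac{q^2}\mu(\delta^2-c\omega). \tag{7}$$
It suffices to show that $c\omega<\delta^2$.

**Step 2: a lower bound on $\delta$.** Let $f=wh$, a decreasing function. By (3) and $\tau(w^2)=1$, we have $\delta=d^{-2}\,\mathbb E\sum_{j,k}\delta_{jk}$, where
$$\delta_{jk}=\tfrac12(w_j^2+w_k^2)-(xf)[x_j,x_k]-\iota\mathbf 1_{j=k}\,x_jf'(x_j).$$
Put $s=a_j+a_k$, $p=a_ja_k$ and $D=s/p+2K+2Kp+K^2sp$. From (2) and $xf=(1-a^2)(1+Ka)$,
$$(xf)[x_j,x_k]=w_jw_k\frac{s+K(s^2-p-1)}D,\qquad r\,|w[x_j,x_k]|=\frac{Kw_jw_k}D .$$
We claim that $(1+K)\big(s+K(s^2-p-1)\big)\le D$. Comparing powers of $K$, it suffices that
$$s\le s/p,\qquad s^2+s-p-1\le2+2p,\qquad s^2-p-1\le sp.$$
These follow from $p\le1$, $s\le1+p$ and $s^2\le2+2p$. Also $D>2+2K$. With $\delta_0=K/(1+K)$ we obtain
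$$\delta_{jk}\ge\tfrac12\delta_0(w_j^2+w_k^2)>2r|w[x_j,x_k]|,\qquad\text{and so}\qquad\delta\ge\delta_0. \tag{8}$$

**Step 3: the case $K\ge10/3$.** Here $\delta^2\ge(10/13)^2>2-\sqrt2$. Suppose that $c\omega\ge\delta^2$. Then $b\delta\le c\nu$ by (7).

Since $1-a^2$ decreases in $w$, Chebyshev's association inequality gives $c\le q\chi$. The random matrices $I$, $Z$ and $ZZ^*-I$ are orthogonal, with squared norms $1$, $1$ and $1+\iota/d\le2$. Put $\xi=\sqrt q\,\nu$. Bessel's inequality for $w$ gives
$$1\ge\chi^2+\xi^2+\tfrac12(q\omega)^2\ge\xi^2+\sqrt2\,q\chi\omega\ge\xi^2+\sqrt2\,\delta^2 .$$
Hence $\xi<\sqrt2-1$.

Let $T=\sqrt q\,b/c$. Then $0<T\le\xi/\delta<1$. The first two identities in (6), together with $m\le\sqrt q$ and $c\le q\chi$, give
$$r\chi+\delta\le\frac bc\,\mu\chi=\frac bc(m+rb+q\nu)\le T+r\chi T^2+T\xi .$$
So $\delta\le T(1+\xi)$, and $\delta^2\le\xi(1+\xi)<2-\sqrt2$. This is a contradiction.

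**Step 4: the case $K\le10/3$.** Put $\kappa=(1+\iota/d)/2$. We prove that
$$\kappa c\le r\delta\qquad\text{and}\qquad r\omega<\kappa\delta. \tag{9}$$
Together these imply $c\omega<\delta^2$.

*First inequality.* We have $\tau(Z^*wH)/\sqrt q=\chi-r\delta$. So (4) gives
$$r\delta=\frac1{d^2}\mathbb E\sum_{j,k}(1+\iota\mathbf 1_{j=k})\frac{x_j+x_k}2\,|w[x_j,x_k]|.$$
Write $t_j=1-a_j^2$, so that $c=d^{-1}\mathbb E\sum_jt_jw_j$. It suffices to prove
$$(x_1+x_2)\,|w[x_1,x_2]|\ge\tfrac12(t_1w_1+t_2w_2).$$
By symmetry and continuity we may assume $a_1>a_2$. By (2), $1>x_1/x_2\ge t_1a_2^2/(t_2a_1^2)$. Therefore
$$\sqrt\varepsilon\,(x_1+x_2)|w[x_1,x_2]|=(a_1-a_2)\frac{x_1+x_2}{x_2-x_1}\ge\frac{t_1a_2^2+t_2a_1^2}{a_1+a_2}\ge\frac{t_1a_1+t_2a_2}2 .$$
The last step is equivalent to $(a_1-a_2)\big[t_2(2a_1+a_2)-t_1(a_1+2a_2)\big]\ge0$, which holds because $t_2\ge t_1$.

*Two pointwise facts.* Let $\theta=Ka^3$, $t=1-a^2$ and $\sigma=\sqrt x$. Primes denote derivatives in $x$. From (2),
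$$w_\sigma=-\frac{\sqrt t\,w^2}{1+\theta},\qquad \frac{w_\sigma}\sigma=-\frac{w^3}{(1+\theta)(1+Ka)},\qquad w_{\sigma\sigma}=\frac{w^3(2-3a^2-\theta)}{(1+\theta)^3}.$$

First, $P(x)=xw(x)$ is concave. Since $4P''=w_{\sigma\sigma}+3w_\sigma/\sigma$, concavity is equivalent to
$$(2-3a^2-\theta)(1+Ka)\le3(1+\theta)^2.$$
After expanding, it suffices that $2K(a-5a^3)\le1+3a^2$. For $K\le10/3$ this follows from
$$100a^3+9a^2-20a+3=(a-0.23)^2(100a+55)+0.01a+0.0905>0 .$$

Second, in the real case $r\,w_{\sigma\sigma}(\sigma_j)<\delta_{jj}$. Indeed, evaluating at $\sigma_j$,
$$\delta_{jj}=w^2-(\sqrt t\,w)_\sigma=w^2\,\frac{2t+\theta}{1+\theta}.$$
Since $K(a-3a^3)\le2K/9<1$, we have $rw=Ka\le1+3\theta\le(1+\theta)^3$. Hence $rw_{\sigma\sigma}\le w^2(2t-\theta)_+<\delta_{jj}$.

*Second inequality.* Integrating by parts once gives $\omega=\tau(Z^*F(H))/\sqrt q$, where
$$F(H)=\mathbb E_{Z''}\big[Dw(H)[Z'']\,Z''\big]$$
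and $w$ is regarded as a matrix function of $H$. This $F$ is equivariant. At $H=\operatorname{diag}\sigma$ we have $Dw[E]_{ij}=w[x_i,x_j](E_{ij}\sigma_j+\sigma_i\overline{E_{ji}})$. So (3) applies with $f_j=F_j/d$, where
$$F_j=\sum_iw[x_i,x_j]+\iota w'(x_j).$$
We bound its terms using $x_jw[x_i,x_j]=P[x_i,x_j]-w_i$ and the concavity of $P$.

- For $j\ne k$,
$$\frac{x_jF_j-x_kF_k}{x_j-x_k}=\sum_iP[x_i,x_j,x_k]+\iota\big(P'[x_j,x_k]-w[x_j,x_k]\big)\le\iota|w[x_j,x_k]|.$$
- Each index $i\ne j$ contributes to $F_j+(1+\iota)x_j\partial_{x_j}F_j$ the amount
$$(1+\iota)P[x_i,x_j,x_j]-\iota w[x_i,x_j]\le\iota|w[x_i,x_j]|.$$
- The remaining contribution is $(1+\iota)\big(w'+(1+\iota)xw''\big)$ at $x_j$. It equals $w_{\sigma\sigma}$ in the real case, and $P''-w'\le|w'|$ in the complex case.

By (8) and the second pointwise fact,
$$r\omega<\frac{1+\iota}{2d^3}\,\mathbb E\sum_{j,k}\delta_{jk}=\frac{1+\iota}{2d}\,\delta\le\kappa\delta .$$
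This proves (9). ∎

## 4. The limiting problem

Let $\Omega$ be the probability space of independent standard Gaussian vectors $g_1,g_2,\ldots\in\mathbb F^d$. Let $\mathcal H=L^2(\Omega;\mathbb F^d)$, with $\langle x,y\rangle=d^{-1}\mathbb E\,x^*y$. The $g_j$ are orthonormal; let $\mathcal G$ be their closed span. Orthogonal subspaces of $\mathcal G$ are independent.

We identify a random $d\times k$ matrix with its $k$ columns, so that $\|v\|^2=\tau(vv^*)$. Operators act column by column. Call $v$ *feasible* if $vv^*=I_d$ almost surely; $k$ is arbitrary. For a linear isometry $\ell:\mathcal H\to\mathcal G$, not necessarily onto, put
$$\Psi_\ell(v)=\lambda\|\mathbb Ev\|^2+2\operatorname{Re}\langle v,\ell v\rangle .$$

**Lemma 7.** *Let $\lambda>1$. For every $\ell$ there is a $d\times d$ matrix $Z$ with columns in $\mathcal G$ such that $\mathbb EZ^*Z=I$ and $\ell u(Z)=\sqrt qZ$.*

*Proof.* Put $Z_0=\ell I$ and $Z_{t+1}=\ell u(Z_t)/\sqrt q$. Since $\ell$ preserves Gram matrices and $\mathbb Eu^*u=qI$, every $Z_t$ has the Gaussian law of Section 1.3. Moreover,
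$$\mathbb EZ_0^*Z_1=(m/\sqrt q)I,\qquad \mathbb EZ_t^*Z_{t+1}=q^{-1}\mathbb E\,u(Z_{t-1})^*u(Z_t).$$
By induction and the symmetries in Section 2.1, all these matrices are real multiples of $I$. So (5) gives
$$\|Z_{t+1}-Z_t\|^2\le\tau(h^2)\|Z_t-Z_{t-1}\|^2.$$
As $r>0$, we have $\tau(h^2)<\tau(w^2)=1$. The sequence converges, and its limit has the stated properties. ∎

**Proposition 8.** *Let $\lambda\ge0$. The following hold for every $\ell$, with $u=u(Z)$ from Lemma 7 when $\lambda>1$.*

*(i) Every feasible $v$ has $\Psi_\ell(v)\le\Phi$.*

*(ii) The supremum of $\Psi_\ell$ over feasible $v$ is $\Phi$.*

*(iii) For each $\eta>0$ there is $\eta'>0$, independent of $k$ and $\ell$, with the following property. If $v$ is feasible and $\Psi_\ell(v)\ge\Phi-\eta'$, then there is a deterministic $B\in\mathbb F^{d\times k}$ such that $\tilde u=vB^*$ satisfies*
$$\mathbb E\|\tilde u-u\|_F^2\le\eta^2,\qquad \mathbb E\|v_1v_2^*-\tilde u_1\tilde u_2^*\|_F^2\le\eta^2 .$$
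*Here the subscripts denote independent copies.*

*Proof.* **The certificate.** Let $\chi=\tau(w)$, which equals $1$ if $\lambda\le1$. Regard $\mathbb E$ as the projection onto constants, and define on $L^4\subset\mathcal H$ the symmetric operator
$$S=\rho+\chi-\lambda\mathbb E-\ell-\ell^*.$$
For feasible $v$ we have $\langle v,Sv\rangle=\Phi-\Psi_\ell(v)$.

We claim that $Su=0$. This is trivial for $\lambda\le1$. For $\lambda>1$, (1) shows that the projection of $u$ onto $\mathcal G$ is $(\chi-r)\sqrt qZ=(\chi-r)\ell u$. So $\ell^*u=(\chi-r)u$, and
$$\lambda\mathbb Eu+\ell u+\ell^*u=H+(\chi-r)u=(\rho+\chi)u .$$

Let $\mathcal K$ be the orthogonal complement of the columns of $u$. Any $v$ with entries in $L^4$ decomposes as $v=uB+v'$, where $B$ is deterministic and the columns of $v'$ lie in $\mathcal K$. For $\lambda\le1$ take $B=0$. Put
$$\Gamma=\ell v',\qquad y=v'-w\Gamma.$$
Since $\ell$ is an isometry, $\Gamma$ is independent of $(u,w)$. Hence the columns of $y$ lie in $\mathcal K$, and
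$$\mathbb Ey=\mathbb Ev',\qquad\langle\Gamma,w\Gamma\rangle=\chi\|v'\|^2.$$
Expanding the square gives
$$\langle v,Sv\rangle=\langle v',Sv'\rangle=\langle y,\rho y\rangle-\lambda\|\mathbb Ey\|^2. \tag{10}$$

**(i)** Let $v$ be feasible and $\Delta=\Phi-\Psi_\ell(v)$.

Suppose $\lambda>1$, and put $M=I-(b/c)u$. Then $\mathbb Ey=\mathbb EM^*y$ and $\mathbb EM^*wM=(\chi-b^2/c)I$. Cauchy–Schwarz, applied to each column, gives $\|\mathbb Ey\|^2\le(\chi-b^2/c)\langle y,\rho y\rangle$. So by (10),
$$\Delta\ge\big(1-\lambda(\chi-b^2/c)\big)\sqrt\varepsilon\,\|y\|^2 ,$$
and the constant is positive by Proposition 6.

Suppose $\lambda\le1$. Then $\Delta\ge\|y-\mathbb Ey\|^2=\|v-\mathbb Ev-\ell v\|^2$. Since $\|\ell v\|=1$, we get $\|v-\mathbb Ev\|\ge1-\sqrt\Delta$. Hence $\|\mathbb Ey\|^2=\|\mathbb Ev\|^2\le2\sqrt\Delta$.

In both cases $\Delta\ge0$, and
$$\|y\|\le C\Delta^{1/4}\qquad\text{whenever }\Delta\le1. \tag{11}$$
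Constants $C$ in this proof do not depend on $k$ or $\ell$.

**(ii)** Since $\tau(w^2)=1$, the operator $A=w\ell$ maps $\mathcal K$ isometrically into itself. The orthogonal complement of its range in $\mathcal K$ is infinite-dimensional. For $\lambda>1$ it contains every function of $Z$ in $\mathcal K$, and for $\lambda\le1$ it contains $\mathcal G^\perp$.

Choose orthonormal $\xi_1,\dots,\xi_k$ in this complement. Then the vectors $A^t\xi_j$, for $t\ge0$ and $j\le k$, are orthonormal. Let $v=[u,v']$, where $v'$ has columns
$$\frac{\sqrt\varepsilon}k\sum_{t=1}^kA^t\xi_j,\qquad j=1,\dots,k.$$
Then $v'=\sqrt{\varepsilon/k}\;w\Gamma_0$, where $\Gamma_0$ is a standard Gaussian $d\times k$ matrix independent of $(u,w)$. So $vv^*\to uu^*+\varepsilon w^2=I$ in $L^2$ as $k\to\infty$.

The sums in $y=v'-Av'$ telescope, giving $\langle y,\rho y\rangle=2\chi\varepsilon/k$. By (10),
$$\Psi_\ell(v)\ge\tau\big((\rho+\chi)vv^*\big)-2\chi\varepsilon/k\longrightarrow\Phi .$$
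The feasible matrix $(vv^*)^{-1/2}v$ is within $\|vv^*-I\|\to0$ of $v$. Since $\Psi_\ell$ is a quadratic form of norm at most $\lambda+2$, (ii) follows.

**(iii)** Put $e=\|y\|$, which is small by (11). Let $Q=d^{-1}\mathbb E\,v'^*v'$. Since $v-y=uB+w\Gamma$ and $vv^*=I$,
$$\mathbb E\|(uB+w\Gamma)(uB+w\Gamma)^*-I\|_F\le Ce .$$
Averaging over $\Gamma\mapsto-\Gamma$ removes the cross terms:
$$\mathbb E\|uBB^*u^*+w\Gamma\Gamma^*w-I\|_F\le Ce.$$
Now use $\mathbb E\Gamma\Gamma^*=(\operatorname{tr}Q)I$ and $I=uu^*+\varepsilon w^2$. Jensen's inequality over $\Gamma$, followed by subtraction, gives
$$\mathbb E\|u(BB^*-I)u^*+(\operatorname{tr}Q-\varepsilon)w^2\|_F\le Ce,\qquad \mathbb E\|w(\Gamma\Gamma^*-(\operatorname{tr}Q)I)w\|_F\le Ce. \tag{12}$$

Because $w\succ0$ is independent of $\Gamma$, the second bound implies $\mathbb E|(\Gamma\Gamma^*)_{11}-\operatorname{tr}Q|\le Ce$. This centered quadratic Gaussian polynomial has variance $(1+\iota)\|Q\|_F^2$. Its $L^1$ and $L^2$ norms agree up to a universal factor, by hypercontractivity. Therefore $\|Q\|_F\le Ce$, and
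$$\mathbb E\|v_1'v_2'^*\|_F^2=d^2\|Q\|_F^2\le Ce^2.$$
This settles the case $\lambda\le1$.

For $\lambda>1$, the map $(M,s)\mapsto\mathbb E\|uMu^*+sw^2\|_F$ is a norm on the finite-dimensional space of Hermitian $M$ and real $s$. Indeed, if it vanishes, then $uMu^*+sw^2=0$ for every value of $H$, by continuity. Taking $H=0$ gives $s=0$, and then $H=I$ gives $M=0$.

So the first bound in (12) gives $\|BB^*-I\|_F\le Ce$. Hence $\|v'B^*\|^2=\operatorname{tr}(BQB^*)\le Ce$. Finally,
$$\tilde u-u=u(BB^*-I)+v'B^*,$$
$$v_1v_2^*-u_1u_2^*=u_1(BB^*-I)u_2^*+u_1(v_2'B^*)^*+(v_1'B^*)u_2^*+v_1'v_2'^* .$$
Every term on the right is $O(\sqrt e)$ in $L^2$. Since $u$ and $\tilde u$ are bounded, (iii) follows. ∎

## 5. Comparison with the Gaussian model

Conjugation by $\operatorname{diag}(G_1,\dots,G_n)$ preserves $\mathcal X$ and assumption (A). In Sections 5 and 6 we therefore take all $G_i=I$. For nonempty $\mathcal S\subseteq\mathcal V_k$ put
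$$M_{\mathcal S}(Y)=N^{-1}\sup_{V\in\mathcal S}\langle Y,VV^*\rangle .$$
In this section $Y=(\lambda/n)GG^*+W$, where $W$ is a full GOE or GUE matrix with off-diagonal variance $1/N$. Restoring the diagonal blocks only adds $(\lambda d+\operatorname{tr}W)/N$ to $M_{\mathcal S}$, and this tends to zero in $L^2$.

**Proposition 9.** *Fix $k$, and let $\mathcal S\subseteq\mathcal V_k$ be deterministic and nonempty. Let $\Psi(\mathcal S)$ be the supremum of $\Psi_\ell(v)$ over all $\ell$ and all $v$ whose law is the empirical law of the blocks of some $V\in\mathcal S$. Then*
$$\mathbb EM_{\mathcal S}(Y)\le\Psi(\mathcal S)+o(1).$$

*Proof.* Let $\Gamma$ be a standard Gaussian $N\times k$ matrix, and put $A_V=V(V^*V)^{1/2}$. The centered processes $\langle W,VV^*\rangle$ and $2N^{-1/2}\operatorname{Re}\operatorname{tr}(A_V^*\Gamma)$ have increment variances
$$\frac{1+\iota}N\|VV^*-V'V'^*\|_F^2\qquad\text{and}\qquad\frac{2(1+\iota)}N\|A_V-A_{V'}\|_F^2 .$$
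The Araki–Yamagami inequality [AY] states that
$$\|(AA^*)^{1/2}-(BB^*)^{1/2}\|_F^2\le2\|A-B\|_F^2.$$
Since $(A_VA_V^*)^{1/2}=VV^*$, the first variance is at most the second.

The Sudakov–Fernique inequality [AT, Theorem 2.2.3] says that, of two Gaussian processes with equal means, the one with larger increment variances has the larger expected supremum. With $Q=V^*V/N$, it gives
$$\mathbb EM_{\mathcal S}(Y)\le\mathbb E\sup_{V\in\mathcal S}\Big\{\frac\lambda d\Big\|\frac1n\sum_iV_i\Big\|_F^2+\frac2N\operatorname{Re}\operatorname{tr}(V^*\Gamma Q^{1/2})\Big\}.$$

Let $\zeta_n$ be the $\mathsf W_2$ distance between the empirical law of the blocks $\Gamma_i$ and the standard Gaussian law on $\mathbb F^{d\times k}$. Then $\mathbb E\zeta_n\to0$.

Fix $\Gamma$ and $V$. Choose $i$ uniformly, put $v=V_i$, and couple $\Gamma_i$ optimally with a standard Gaussian matrix $\gamma$. Realize the pair $(v,\gamma)$ on $\Omega$ with $\gamma=(g_1,\dots,g_k)$, using $g_{k+1}$ for additional randomness.

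The columns of $v$ and of $\gamma Q^{1/2}$ have the same Gram matrix $Q$. So $v\mapsto\gamma Q^{1/2}$ extends to an isometry $\ell:\mathcal H\to\mathcal G$. Since $\operatorname{tr}Q=1$, the expression in braces is at most $\Psi_\ell(v)+2\zeta_n$. ∎

**Proposition 10.** *For every $\eta>0$ there is $k$ such that $M_{\mathcal V_k}(Y)\ge\Phi-\eta$ whp.*

*Proof.* Choose an orthonormal basis $(e_j)$ of $\mathcal H$ such that $e_j$ depends only on $g_1,\dots,g_{j-1}$. To obtain one, enumerate the vector-valued Hermite basis and at each step take the first unused admissible element. Define $\ell e_j=g_j$. By Proposition 8(ii) there is a feasible $v$, with some number $k$ of columns, such that $\Psi_\ell(v)>\Phi-\eta/2$.

Take $n$ independent samples from $\Omega$. For $x\in\mathcal H$, let $\mathbf x\in\mathbb F^N$ be the stack of its sampled values. Then $\mathbf x^*\mathbf y/N\to\langle x,y\rangle$ by the law of large numbers. Also $\mathbf v\in\mathcal V_k$, and the $\mathbf g_j$ are independent standard Gaussian vectors.

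Fix $L$. Apply Gram–Schmidt to $\mathbf e_1,\dots,\mathbf e_L$, with a fixed rule at any degenerate step, to get orthonormal vectors $o_1,\dots,o_L$. Then $o_j$ depends only on $\mathbf g_1,\dots,\mathbf g_{j-1}$, and $|o_j-\mathbf e_j/\sqrt N|\to0$. Let $P_j$ project onto the orthogonal complement of $o_1,\dots,o_j$.

Take an independent copy $W'$ of $W$ and independent real $z_j\sim N(0,1+\iota)$. Set
$$W^{(j)}=P_jW'P_j+\frac1{\sqrt N}\sum_{i\le j}\big(P_i\mathbf g_io_i^*+o_i\mathbf g_i^*P_i+z_io_io_i^*\big).$$
Condition on $(\mathbf g_i,z_i)_{i<j}$, which determine $o_1,\dots,o_j$. By rotation invariance, $P_{j-1}W'P_{j-1}$ has the same law as $P_jW'P_j$ plus the $j$-th term of the normalized sum. So all $W^{(j)}$ have the law of $W$, and we may take $W=W^{(L)}$.

Then $o_j^*Wo_j\to0$, and for $j<i\le L$,
$$o_i^*Wo_j=o_i^*\mathbf g_j/\sqrt N\to\langle e_i,g_j\rangle.$$
Since $\langle g_i,e_j\rangle=0$ for $i\ge j$, these limits equal $\langle e_i,(\ell+\ell^*)e_j\rangle$ in both cases.

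Let $v_L$ be the projection of $v$ onto the span of $e_1,\dots,e_L$. We have shown that $\langle Y,\mathbf v_L\mathbf v_L^*\rangle/N\to\Psi_\ell(v_L)$ in probability. As $\|Y\|_{\rm op}\le\lambda+3$ whp, taking $L$ large gives $\langle Y,\mathbf v\mathbf v^*\rangle/N\ge\Phi-\eta$ whp. ∎

## 6. Proof of Theorem 1

Now let $Y$ satisfy (A), and let $Y^{\rm G}$ follow the Gaussian model. Write
$$\|Y\|_{\infty\to1}=\max\{|s^*Yt|:\|s\|_\infty,\|t\|_\infty\le1\}.$$

**Lemma 11.** *There is a constant $C$ such that $\|Y\|_{\infty\to1}\le CN$ whp. For fixed $k$ and deterministic nonempty $\mathcal S\subseteq\mathcal V_k$,*
$$M_{\mathcal S}(Y)-\mathbb EM_{\mathcal S}(Y^{\rm G})\to0\quad\text{in probability}.$$

*Proof.* Let $\mathcal M$ be a deterministic family of matrices with uniformly bounded entries, and put $F(Y)=\sup_{M\in\mathcal M}\operatorname{Re}\operatorname{tr}(YM)$. This function is $O(1)$-Lipschitz in each block. By the Efron–Stein inequality, $\operatorname{Var}F(Y)=O(n)$.

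Suppose that $\log|\mathcal M|=O(n)$. The smooth maximum
$$\beta^{-1}\log\sum_{M\in\mathcal M}\exp(\beta\operatorname{Re}\operatorname{tr}YM)$$
is within $O(n/\beta)$ of $F$. Its first three derivatives in any one block are bounded by a constant depending on $\beta$. Replace the blocks of $Y$ by those of $Y^{\rm G}$ one at a time. By Taylor expansion at zero and (A), each replacement changes the expectation by $o(1/n)$. Letting $n\to\infty$ and then $\beta\to\infty$ gives
$$\mathbb EF(Y)-\mathbb EF(Y^{\rm G})=o(n). \tag{13}$$

Apply (13) to the matrices $ts^*$, where $s$ and $t$ have entries $\pm1$ in the real case and $\pm1\pm\mathrm i$ in the complex case. The corresponding $F$ dominates $\|\cdot\|_{\infty\to1}$ and is at most $2N\|\cdot\|_{\rm op}$. So $\|Y\|_{\infty\to1}\le CN$, both in expectation and whp.

Next, partition $\{A\in\mathbb F^{d\times k}:AA^*=I\}$ into finitely many cells of diameter at most $\eta$. Keep one point of $\mathcal S$ from each product of cells that meets $\mathcal S$. This leaves $e^{O(n)}$ points and changes $M_{\mathcal S}$ by at most $2k\eta\|Y\|_{\infty\to1}/N$. Apply (13), let $\eta\to0$, and use the variance bound. ∎

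**Lemma 12.** *There are constants $\alpha_k\in(0,1)$ and $\beta_k$, for $k\ge d$, with $\alpha_k\to1$ and $\beta_k\to0$, such that the following holds. For all $n$ and $X\in\mathcal X$ there are a random $V\in\mathcal V_k$ and a matrix $X'\in\mathcal X$ with*
$$\mathbb EVV^*=\alpha_k^2X+(1-\alpha_k^2)X',\qquad \mathbb E\|VV^*-X\|_F^2\le\beta_kn^2 .$$

*Proof.* Let $A\in\mathbb F^{N\times k}$ have independent centered Gaussian columns of covariance $X/k$. Put $V_i=(A_iA_i^*)^{-1/2}A_i$, and define $\alpha_k$ by $\mathbb E(A_iA_i^*)^{1/2}=\alpha_kI$. Then $\alpha_k<1$ and $\alpha_k\to1$.

Since $A_j-X_{ji}A_i$ is independent of $A_i$, we have $\mathbb EVA^*=\alpha_kX$. Hence
$$\mathbb EVV^*-\alpha_k^2X=\mathbb E(V-\alpha_kA)(V-\alpha_kA)^*\succeq0.$$
The diagonal blocks of this matrix are $(1-\alpha_k^2)I$, which proves the first claim. The second follows from $\mathbb E\|A_iA_j^*-X_{ij}\|_F^2=O(1/k)$ and $\mathbb E\|V_i-A_i\|_F^4\to0$. ∎

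Put $\mathrm{Rg}(Y)=\mathrm{SDP}(Y)+\mathrm{SDP}(-Y)$. Lemma 12 gives
$$\mathbb E_V\langle Y,VV^*\rangle\ge\langle Y,X\rangle-(1-\alpha_k^2)\mathrm{Rg}(Y). \tag{14}$$
Applying this to maximizers for $Y$ and $-Y$ yields $(2\alpha_k^2-1)\mathrm{Rg}(Y)\le2k\|Y\|_{\infty\to1}$. Fixing one large $k$, we get a constant $C_0$ with
$$\mathrm{Rg}(Y)\le C_0N\quad\text{whp}. \tag{15}$$

**Part (b).** Proposition 10 and Lemma 11, applied to both $Y^{\rm G}$ and $Y$, give the lower bound. For each fixed $k$, Propositions 8(i) and 9 and Lemma 11 give $M_{\mathcal V_k}(Y)\le\Phi+o(1)$ whp. By (14) and (15), whp
$$\mathrm{SDP}(Y)/N\le M_{\mathcal V_k}(Y)+C_0(1-\alpha_k^2).$$
Letting $k\to\infty$ gives the upper bound.

**Part (c).** Let $\eta_1$ be the tolerance supplied by Proposition 8(iii) for accuracy $\eta/2$. It does not depend on $k$. Choose $k$ such that $C_0(1-\alpha_k^2)\le\eta_1/20$ and $\beta_k\le\eta^2/8$.

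Let $\mathcal S$ be the deterministic set of $V\in\mathcal V_k$ for which $VV^*$ is not $\eta/2$-typical. If $\mathcal S$ is nonempty, then $\Psi(\mathcal S)\le\Phi-\eta_1$. Otherwise Proposition 8(iii) would supply a witness $U=VB^*$ for some $V\in\mathcal S$. By Proposition 9, Lemma 11 and part (b), whp every $V\in\mathcal V_k$ with
$$\mathrm{SDP}(Y)-\langle Y,VV^*\rangle\le\eta_1N/2 \tag{16}$$
lies outside $\mathcal S$.

Work on this event and the event (15). Let $X\in\mathcal X$ satisfy $\langle Y,X\rangle\ge\mathrm{SDP}(Y)-\eta_1N/20$, and round it by Lemma 12. The left side of (16) is nonnegative and has mean at most $\eta_1N/10$. So (16) fails with probability at most $1/5$. Also, $\|VV^*-X\|_F>\eta n/2$ has probability at most $1/2$. Some realization avoids both events, and therefore $X$ is $\eta$-typical.

**Part (a).** Existence is Proposition 5. The proof of (c) applies to any solution of (1) in the stated range. It shows that a maximizer $X$ satisfies
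$$\lambda_{\max}(X)/n\to q,\qquad \langle GG^*,X\rangle/(nN)\to\mu^2/\lambda^2.$$
So $q$ and $\mu$ are determined by $\lambda$. Then $r$ is determined as well, because $\tau(uu^*)$ is strictly decreasing in $r$. ∎

## 7. Proofs of the corollaries

*Corollary 2.* Apply Theorem 1(c) with $\eta\to0$ slowly. Then $\|X-UU^*\|_F=o(n)$ and $U^*U/n\to\mathbb Eu^*u=qI$. Weyl's inequality gives the eigenvalue limits. Since $\operatorname{tr}X/n=d>qd$, the rank diverges.

The Davis–Kahan theorem gives $O\in\mathcal U$ with $\|\hat UO-U\|_F=o(\sqrt n)$, which proves the convergence in $\mathsf W_2$. The error formula follows from $\mathbb Eu=(\mu/\lambda)I$ and $\tau(uu^*)=q$. For $\mathbb Z_2$, the variable $u$ has no atom at zero and has the sign of $\mu+\sqrt qZ$. ∎

*Corollary 3.* The map $H\mapsto u$ is an equivariant homeomorphism from $\mathbb F^{d\times d}$ onto the open unit ball of the operator norm. Let $\hat H_i$ be the preimage of $\hat U_i$, or zero if $\hat U_i$ lies outside that ball. By Corollary 2, the empirical law of $G_i^*\hat H_iO$ converges weakly to $\mathrm{Law}(H)$.

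It remains to estimate $O$ modulo $\mathfrak G$. Let $g$ be an independent Haar element of $\mathfrak G$. For $A\in\mathcal U$, let $P_A$ be the law of $gHA$, which is also the law of $\mu gA+\sqrt qZ$. Gaussian convolution is injective, so $P_A=P_I$ exactly when $A\in\mathfrak G$.

Let $\hat P_A$ be the law of $g\hat H_iA$ with $i$ uniform. This law is a function of the data. Since $G_i\in\mathfrak G$, the bounded-Lipschitz distance between $\hat P_A$ and $P_{O^*A}$ tends to zero uniformly in $A$. Choose $\hat A$ to minimize the distance from $\hat P_A$ to $P_I$. By compactness, $O^*\hat A=g_0+o(1)$ for some $g_0\in\mathfrak G$.

Put $\hat G_i=\Pi(\hat H_i\hat A)$. The projection $\Pi$ is single-valued, continuous and $\mathfrak G$-equivariant at almost every matrix. The continuous mapping theorem finishes the proof. ∎

*Corollary 4.* By the Grothendieck-type inequality of [MMMO], for $k>d+1$ every local maximizer on $\mathcal V_k$ satisfies
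$$\langle Y,VV^*\rangle\ge\mathrm{SDP}(Y)-\frac{\mathrm{Rg}(Y)}{2k/(d+1)-1}.$$
Combine this with (15) and Theorem 1(c). ∎

## Appendix: the geometric conjecture of Liu, Yue and So

This appendix is independent of the rest of the paper. Conjecture 1 of [LYS] asserts that every closed subgroup $\mathfrak G\subseteq O(d)$ admits constants $\alpha\ge1$ and $\beta\in(0,1]$ with
$$\alpha^{-1}\operatorname{dist}(X,\mathfrak G)\le\operatorname{tr}(I-X^\top\Pi(X))\le\beta^{-1}(d-\|X\|_F^2)\qquad\text{for all }X\in\operatorname{conv}\mathfrak G .$$
It holds, with $\beta=1$.

Write $X=\mathbb Eg$ for a random $g\in\mathfrak G$, and translate by $\Pi(X)^\top$ so that $\Pi(X)=I$. Then $\|X\|_F^2=\mathbb E\langle X,g\rangle\le\operatorname{tr}X$, which is the right inequality.

Let $P$ project onto the orthogonal complement of the Lie algebra of $\mathfrak G$. First-order optimality of $\Pi(X)=I$ gives $PX=X$, and $PI=I$ because the Lie algebra consists of skew matrices. Also $\|P(g-I)\|_F\le C\|g-I\|_F^2$ on $\mathfrak G$: use the exponential chart near $I$, and the trivial bound elsewhere. Hence
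$$\|X-I\|_F=\|\mathbb EP(g-I)\|_F\le C\,\mathbb E\|g-I\|_F^2=2C\operatorname{tr}(I-X).\qquad∎$$
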